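\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\C}{\mathcal{C}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\half}{[\tfrac12]}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Traces of braids and modular data\\ in Unitary Modular Tensor Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all braids to which Bantay's trace formula extends. The traces of a braid in the channels of a unitary modular tensor category (UMTC) are determined by the modular data if and only if the braid has zero topological entropy. More generally, the invariants of a link in a closed 3-manifold are determined by the modular data if and only if its exterior is a graph manifold. As applications to classification, we show that the invariants of all links determine a UMTC, and that those of links with a bounded number of components never suffice.
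\end{abstract}

\section{Introduction}

Bantay's formula \cite{Ban97} expresses the trace of a self-braiding, in any channel, through the matrices $S$ and $T$. Giorgetti and Rehren \cite{GR17} proved it for UMTCs. Using the generalized Frobenius-Schur indicators of \cite{NgSc10}, Barter, Jones and Tucker \cite{BJT16} extended it to a class of braids which includes the periodic ones; see also \cite{NRW24}. It cannot extend to every braid. Mignard and Schauenburg \cite{MS17} found inequivalent UMTCs with the same modular data, and these are told apart by the Whitehead link \cite{BDG18}, the Borromean rings \cite{KMS18}, a list of small knots and links \cite{DT18}, and a surgery on the figure-eight knot \cite{She26}. These results come from computations with individual examples. The expectation that hyperbolic pieces are exactly what lies beyond modular data is formulated in \cite[Sec.~4.3]{Ang26}.

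We prove that this is so, for all braids (Theorem \ref{thm:main}) and for all links in all closed oriented 3-manifolds (Theorem \ref{thm:links}). The positive half assembles known techniques. The new part is the converse: every hyperbolic piece separates arbitrarily many UMTCs with the same modular data. These are twisted doubles of groups $\SL_m(\FF_p)$, and the hyperbolic volume reaches them through reduction modulo $p$ in algebraic $K$-theory. We then answer a question of Delaney and Tran \cite[Question 5.1]{DT18} by showing that links form a complete set of invariants of UMTCs. We also extend to any number of components the theorem of Luo and Tian \cite{LT26} that links with two components do not.

\section{Traces of braids}

Let $\C$ be a UMTC with braiding $\varepsilon$ and irreducible objects $a_i$, $i\in\Delta$, where $a_0=\id$. We write $d_i$, $\omega_i$, $N_{ij}^k$ for the dimensions, phases and fusion rules, and put
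$$D=\Big(\sum_i d_i^2\Big)^{1/2},\qquad S_{ij}=\frac1D\sum_k N_{ij}^k\frac{\omega_i\omega_j}{\omega_k}d_k,\qquad T=\mathrm{diag}(\omega_i).$$
An \emph{isomorphism of modular data} of two UMTCs is a bijection $\phi:\Delta\to\Delta'$ preserving $0$, $S$ and $T$. A family of numbers indexed by labels in $\Delta$ is \emph{determined by the modular data} if every such $\phi$ preserves it. Any formula in $S$ and $T$ has this property.

\begin{definition}
A \emph{colouring} of a braid $\beta\in B_n$ is a tuple $\bi\in\Delta^n$ which is constant on the cycles of the permutation of $\beta$. The braiding gives a unitary $\varepsilon(\beta)$ on $a_{i_1}\times\dots\times a_{i_n}$. Its trace in the channel $k$ is
$$\tau_{k,\bi}(\beta):=\sum_e (t^e)^*\circ\varepsilon(\beta)\circ t^e ,$$
where $t^e$ runs over an orthonormal basis of $\Hom(a_k,a_{i_1}\times\dots\times a_{i_n})$. We write $\tau_{k,i}(\beta)$ when all strands have colour $i$. Bantay's trace is $\tau_{k,i}(\sigma_1)$ for the generator $\sigma_1$ of $B_2$.
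\end{definition}

A braid has \emph{zero entropy} if its Nielsen-Thurston decomposition, as a mapping class of the punctured disc, has no pseudo-Anosov component. For a finite group $G$ and $\alpha\in H^3(G,U(1))$, we denote by $\C(G,\alpha)$ the Drinfeld centre of $\mathrm{Vec}_G^\alpha$. It is a UMTC with integer dimensions and $D=|G|$.

\begin{theorem}\label{thm:main}
The traces $\tau_{k,\bi}(\beta)$ are determined by the modular data if and only if $\beta$ has zero entropy. More precisely:
\begin{enumerate}
\item[(i)] If $\beta$ has zero entropy, they are computed from $S$ and $T$ by the recursion (\ref{eq:rec}) below.
\item[(ii)] Let $\beta$ have positive entropy, and let $r$ be the number of cycles of its permutation. There is an integer $m$ such that, for infinitely many primes $\ell$ and a suitable prime $p=p(\ell)$, there are $(\ell-1)/2$ categories $\C(\SL_m(\FF_p),\alpha)$ with isomorphic modular data on which
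$$Q_\beta:=\sum_{i,k\in\Delta} d_i^{\,2-2r}\,|\tau_{k,i}(\beta)|^2$$
takes pairwise different values.
\end{enumerate}
\end{theorem}

\begin{remark}
Statement (ii) involves only constant colourings and absolute values, and $Q_\beta$ does not depend on the labelling of the sectors. So the failure cannot be repaired by choosing another isomorphism of modular data.
\end{remark}

We use the following properties of the Reshetikhin-Turaev theory $Z$ of $\C$, normalized by $Z(S^3)=D^{-1}$ \cite[Ch.~II, IV]{Tur94}, \cite[Ch.~3, 4]{BaKi01}. The Hilbert space of the torus is $V=\CC^\Delta$. Its orthonormal basis vector $e_k$ is the solid torus with core coloured by $k$, and the fusion product is $e_ie_j=\sum_kN_{ij}^ke_k$.
\begin{enumerate}
\item[(T1)] A compact oriented 3-manifold $X$ bounded by parametrized tori has a tensor $Z(X)$, with one index per torus. If $X$ is the exterior of a framed oriented link $L\subset M$, its entries are the coloured invariants $Z(M,L;\bi)$. Gluing is contraction, and reversing the orientation is complex conjugation.
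\item[(T2)] A change of parametrization acts on $V$ by a word in $S$ and $T$.
\item[(T3)] The empty solid torus gives $e_0$. Let $\Sigma_s$ be the sphere with $s$ holes. With the circle factor as longitude, $\Sigma_3\times S^1$ gives the fusion product. With the circle factor as meridian, $\Sigma_{2r}\times S^1$, as a cobordism from $r$ tori to $r$ tori, gives $\sum_jS_{0j}^{2-2r}E_j^{\otimes r}$, where $E_j$ projects onto $e_j$. This is the Verlinde formula.
\end{enumerate}
These rules hold up to powers of $\xi=D^{-1}\sum_id_i^2\omega_i$, with exponents independent of $\C$. For $\C(G,\alpha)$ one has $\xi=1$, and for closed connected $M$ one obtains the Dijkgraaf-Witten invariant \cite{DW90}, \cite{TV17}
\begin{equation}\label{eq:DW}
Z(M)=\frac1{|G|}\sum_{\rho:\pi_1M\to G}\langle\alpha,\rho_*[M]\rangle .
\end{equation}

For a coloured braid put $v(\beta)=\sum_k\tau_{k,\bi}(\beta)e_k$. Resolving the identity of $a_{i_1}\times\dots\times a_{i_n}$ into channels shows that $v(\beta)$ is the vector of the closure of $\beta$ in the solid torus, with blackboard framing. It is invariant under conjugation of $\beta$. A single strand of colour $i$ gives $e_i$, and the empty braid gives $e_0$.

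Suppose that $\beta$ has zero entropy and at least two strands. Collapse the discs bounded by the outermost curves of its canonical reduction system. The resulting braid has at least two strands and is periodic, hence conjugate to a rigid rotation. Its closure consists of $g\geq1$ parallel curves on a concentric torus, and possibly the core. Each of the $g$ curves winds $b\geq1$ times along the longitude and $c$ times along the meridian, with $\gcd(b,c)=1$. The closure of $\beta$ is recovered by inserting, with blackboard framing, closed braids $\beta_1,\dots,\beta_g$ along these curves and a closed braid $\beta_0$, possibly empty, along the core. All of them have zero entropy and fewer strands than $\beta$.

\begin{proposition}\label{prop:rec}
Let $N(x)$ denote multiplication by $x\in V$. Let $U$ be a word in $S^{\pm1}$, $T^{\pm1}$ whose image under
$S\mapsto\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$,
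$T\mapsto\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$
has first column $\binom bc$. Then
\begin{equation}\label{eq:rec}
v(\beta)=U\;N\big(T^{-c}v(\beta_1)\big)\cdots N\big(T^{-c}v(\beta_g)\big)\;U^{-1}\,v(\beta_0).
\end{equation}
\end{proposition}

\begin{proof}
Let $W_{b,c}(x)$ be the operator on $V$ which adds a curve of class $(b,c)$ on the boundary of the solid torus, coloured by $x$ and framed by the surface. Then $W_{1,0}(x)=N(x)$. Conjugation by $S$ or $T$ moves the curve by the corresponding mapping class, which is the displayed matrix. Hence $W_{b,c}(x)=UN(x)U^{-1}$.

Inserting the closed braid $\beta_j$ along a framed curve amounts to colouring the curve by $v(\beta_j)$. The surface framing of a $(b,c)$ curve exceeds its blackboard framing by $c$, so in the surface framing the colour is $T^{-c}v(\beta_j)$. Applying the $g$ operators to $v(\beta_0)$ gives (\ref{eq:rec}).
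\end{proof}

\begin{remark}
For $\sigma_1\in B_2$ we have $g=1$, $(b,c)=(2,1)$ and $U=S^{-1}T^{-2}$. Thus $v(\sigma_1)=\omega_i^{-1}S^{-1}T^{-2}N(e_i)T^2Se_0$. By Frobenius reciprocity this reads
$$\tau_{k,i}(\sigma_1)=\omega_i^{-1}\sum_{j,l}\overline{S_{jk}}\,S_{l0}\,N_{jl}^i\,\frac{\omega_l^2}{\omega_j^2},$$
the formula of \cite{Ban97}, \cite{GR17}. The periodic case of (\ref{eq:rec}) is a version of the formulas in \cite{RJ93}, \cite{NgSc10}, \cite{BJT16}, and cabling operators are discussed in \cite{Ang26}. Powers of a braid of zero entropy have zero entropy, so (\ref{eq:rec}) also gives the eigenvalues of $\varepsilon(\beta)$ in each channel, with multiplicities.
\end{remark}

Part (ii) of the theorem rests on a statement about closed manifolds. Recall that a closed oriented 3-manifold has positive simplicial volume if and only if one of its prime summands has a hyperbolic piece \cite{Som81}.

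\begin{proposition}\label{prop:closed}
Let $M$ be a closed connected oriented 3-manifold of positive simplicial volume. There is an integer $m$ with the following property. For infinitely many primes $\ell$ there are a prime $p$ and a cocycle $\alpha$ on $G=\SL_m(\FF_p)$, with values in the group $\mu_\ell$ of $\ell$-th roots of unity, such that the categories
$$\C_u=\C(G,\alpha^u),\qquad u\text{ a non-zero square modulo }\ell,$$
have isomorphic modular data and pairwise different invariants $Z_{\C_u}(M)$.
\end{proposition}

The idea is that the modular data do not change when $\alpha$ is raised to a square power. The classes $\rho_*[M]$ in (\ref{eq:DW}), however, take too few values to be symmetric under multiplication by squares. We need four facts on $K_3$.
\begin{enumerate}
\item[(K1)] Let $A$ be a field, a ring of $S$-integers in a number field, or the coordinate ring of a smooth affine curve over a finite field. Then $\SL(A)$ is generated by elementary matrices \cite{BMS67}. The Hurewicz map $K_3(A)\to H_3(\SL(A),\ZZ)$ is therefore onto, with kernel killed by $2$ \cite[Sec.~IV.1]{Wei13}.
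\item[(K2)] $K_3(\FF_q)\cong\ZZ/(q^2-1)$, and extensions of finite fields induce injections on $K_3$. If $A$ is the coordinate ring of a smooth, geometrically connected affine curve over $\FF_q$, then $K_3(\FF_q)\to K_3(A)$ is an isomorphism (Quillen, Harder, Soul\'e; see \cite[Sec.~IV.1, V.6, VI.6]{Wei13}).
\item[(K3)] For an odd prime $\ell$ there is a homomorphism $c_\ell:K_3(A)\to H^1_{\text{\'et}}(A,\mu_\ell^{\otimes2})$, the \'etale Chern class, natural in the $\ZZ[1/\ell]$-algebra $A$ \cite{Sou79}. For a number field $F$, the group $K_3(F)$ is finitely generated \cite{Wei13}, and the kernel of $c_\ell$ is $\ell K_3(F)$ \cite{Lev89}, \cite{MeSu90}. (Here one uses that Milnor's $K_3$ of $F$ is killed by $2$.)
\item[(K4)] The holonomy of a closed oriented hyperbolic 3-manifold $W$ lifts to $\SL_2(\CC)$ and can be conjugated into $\SL_2(F)$ for a number field $F$. The Borel class $H_3(\SL(\CC),\ZZ)\to\mathbb{R}$ takes on the image of $[W]$ a non-zero multiple of the volume of $W$ \cite{Gon99}.
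\end{enumerate}
By (K1), a representation $\rho:\pi_1M\to\SL_m(A)$ defines an element
$$[M,\rho]:=\rho_*[M]\in H_3(\SL(A),\ZZ)\half\cong K_3(A)\half ,$$
which is natural in $A$.

\begin{proof}[Proof of Proposition \ref{prop:closed}]
Put $\pi=\pi_1M$.

\emph{Step 1. There are a number field $F$ and $\rho_0:\pi\to\SL_m(F)$ such that $[M,\rho_0]$ has infinite order.}
By Sun's theorem \cite[Thm.~1.2]{Sun21}, a closed oriented 3-manifold of positive simplicial volume has a finite cover with a map of degree one onto any prescribed closed oriented 3-manifold. Take a hyperbolic $W$ as the target. After passing to a further cover, we have a regular cover $M'\to M$, of degree $h$ say, and a map $M'\to W$ of non-zero degree. Pull back the holonomy of $W$ to $\rho':\pi_1M'\to\SL_2(F)$. By (K4), $[M',\rho']$ has infinite order.

Let $\rho_0$ be the representation of $\pi$ induced from $\rho'$, and let $m=2h$. It has determinant one, since a permutation of blocks of size two is even. Its restriction to $\pi_1M'$ is the direct sum of the $h$ translates of $\rho'$ by deck transformations. These preserve the orientation, so each translate has class $[M',\rho']$.

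Over a field, the class is invariant under conjugation by $\mathrm{GL}$. It is also additive under direct sums. Indeed, block sum induces the product on the H-space $B=B\SL(F)^+$, and $H_3(B\times B)=H_3(B)\oplus H_3(B)$ because $B$ is simply connected. Therefore
$$h\,[M,\rho_0]=[M',\rho_0|_{\pi_1M'}]=h\,[M',\rho'],$$
which proves the claim.

\emph{Step 2. For all but finitely many primes $\ell$ there are a prime $p$ and $\rho_1:\pi\to\SL_m(\FF_p)$ such that $[M,\rho_1]$ is not divisible by $\ell$ in $K_3(\FF_p)\half$.}
Choose an integer $f\geq1$ such that $\rho_0$ has entries in $A=\mathcal O_F[1/f]$, and let $x=[M,\rho_0]\in K_3(A)\half$. The image of $x$ in the finitely generated $\ZZ\half$-module $K_3(F)\half$ has infinite order. So it is divisible by only finitely many primes. For every other odd prime $\ell$, the class $c_\ell(x)$ is non-zero over $F$ by (K3).

It stays non-zero over $F'=F(\mu_\ell)$, because $[F':F]$ is prime to $\ell$. Over $F'$ the coefficients are constant. Thus $c_\ell(x)$ is a non-trivial character of order $\ell$ of the absolute Galois group of $F'$, unramified outside $f\ell$. By Chebotarev's theorem it is non-trivial on the Frobenius element of some prime $\mathfrak p\nmid f\ell$ of $F'$ of absolute degree one. Let $\FF_p$ be the residue field, and let $\rho_1$ be the reduction of $\rho_0$ modulo $\mathfrak p$. By naturality $c_\ell([M,\rho_1])\neq0$, so $[M,\rho_1]$ is not divisible by $\ell$.

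\emph{Step 3. There is an integer $\kappa$ such that, for every prime $p$, the map $\rho\mapsto[M,\rho]$ takes at most $\kappa$ values on $\Hom(\pi,\SL_m(\FF_p))$.}
A finite presentation of $\pi$ describes $\Hom(\pi,\SL_m(\overline{\FF}_p))$ as an affine algebraic set, defined by integer polynomials which do not depend on $p$. By B\'ezout's inequality, the number of its irreducible components has a bound $\kappa$ independent of $p$. It suffices to show that two $\FF_p$-points $\rho\neq\tilde\rho$ on one component have the same class.

Two points of an irreducible variety lie on an irreducible curve in it. Normalize this curve and descend to a sufficiently large finite field $\FF_q$. We obtain a smooth, geometrically connected affine curve with coordinate ring $R$, a representation $\pi\to\SL_m(R)$, and two $\FF_q$-algebra maps $R\to\FF_q$ which specialize it to $\rho$ and $\tilde\rho$. On $K_3$, both maps are left inverses of the isomorphism $K_3(\FF_q)\to K_3(R)$ of (K2), so they coincide. Hence $[M,\rho]=[M,\tilde\rho]$ in $K_3(\FF_q)\half$. By injectivity the same holds in $K_3(\FF_p)\half$.

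\emph{Step 4. Choice of $\alpha$, and separation.}
Take a prime $\ell\equiv-1$ modulo $2\cdot\kappa!$ to which Step 2 applies. There are infinitely many, by Dirichlet's theorem. Then $(\ell-1)/2$ is prime to $\kappa!$. With $p$ and $\rho_1$ from Step 2, choose a homomorphism $\chi:K_3(\FF_p)\half\to\mu_\ell$ which is non-trivial on $[M,\rho_1]$. Compose it with $H_3(G,\ZZ)\to K_3(\FF_p)\half$. By the universal coefficient theorem we get a $\mu_\ell$-valued cocycle $\alpha$ with $\langle\alpha,\rho_*[M]\rangle=\chi([M,\rho])$ for all $\rho:\pi\to G$.

Let $\zeta=e^{2\pi i/\ell}$. For $y\in\FF_\ell$, let $n_y$ be the number of $\rho$ with $\chi([M,\rho])=\zeta^y$. By Steps 2 and 3, the set $\Omega=\{y\neq0: n_y>0\}$ satisfies $1\leq|\Omega|\leq\kappa$. By (\ref{eq:DW}),
$$|G|\,Z_{\C_u}(M)=\sum_{y\in\FF_\ell}n_{y/u}\,\zeta^y .$$
Suppose that two non-zero squares $u,u'$ give the same value. The only rational relations among the $\zeta^y$ are the multiples of $\sum_y\zeta^y=0$. So $n_{y/u}-n_{y/u'}$ is independent of $y$, and it vanishes at $y=0$. Hence multiplication by $u/u'$ preserves $\Omega$. The group generated by $u/u'$ acts freely on $\Omega$, so its order is at most $\kappa$. This order also divides $(\ell-1)/2$, and therefore $u=u'$.

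\emph{Step 5. The modular data agree.}
This is the argument of \cite[Sec.~4]{MS17}. Write $u=w^2$, and choose a field automorphism $\sigma$ of $\CC$ with $\sigma(\zeta)=\zeta^w$. Applying $\sigma^2$ to the structure constants turns $\C_1$ into $\C_u$. So the modular data of $\C_u$ are $\sigma^2(S)$, $\sigma^2(T)$, where $S,T$ are those of $\C_1$. Since $\C_1$ has integer dimensions, $D=|G|$ and $\xi=1$, Galois symmetry \cite[Thm.~II]{DLN15} provides a permutation $\hat\sigma$ of $\Delta$ fixing $0$, with
$$\sigma^2(S_{ij})=S_{\hat\sigma(i),\hat\sigma(j)},\qquad \sigma^2(\omega_i)=\omega_{\hat\sigma(i)}.$$
This is an isomorphism of modular data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from Proposition \ref{prop:rec} by induction on the number of strands, since $S$ determines the fusion product.

For (ii), let $X$ be the exterior of the closure of $\beta$ in the solid torus. It is the mapping torus of $\beta$ on the disc with $n\geq3$ holes, so it is irreducible and has incompressible boundary. By Thurston's theorem \cite{Thu98}, a pseudo-Anosov component of $\beta$ gives a hyperbolic piece of $X$.

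The boundary of $X$ consists of one outer torus and $r$ inner tori. Glue $X$ to $-X$ along the outer torus by the identity. Between the $r$ inner tori of $X$ and those of $-X$ insert the cobordism $\Sigma_{2r}\times S^1$, with its circle factor matched to the oriented meridians of the strands. Call the resulting closed connected manifold $M_\beta$. All the gluing tori are incompressible, so $M_\beta$ has a hyperbolic piece and hence positive simplicial volume.

The entries of $Z(X)$ are the numbers $\tau_{k,\bi}(\beta)$. By (T1) and (T3), whenever $\xi=1$,
$$Z(M_\beta)=\sum_{i,k}S_{0i}^{2-2r}\,|\tau_{k,i}(\beta)|^2=D^{2r-2}Q_\beta .$$
Now apply Proposition \ref{prop:closed} to $M_\beta$, and note that $D=|G|$ for all the $\C_u$.
\end{proof}

\begin{remark}
The detection of classes in $K_3$ of a number field by Chern classes and Chebotarev's theorem, as in Step 2, is known; compare \cite{CGZ23}. Finite quotients, $K_3$ and hyperbolic volume are related in Liu's work on profinite rigidity \cite{Liu21}. Dijkgraaf-Witten invariants for $\SL_2(\FF_q)$ are studied through the Bloch group in \cite{Yan25}. The point of our proof is to set these arithmetic classes, with the uniform bound of Step 3, against the Galois symmetry of \cite{MS17}. The groups depend on $\beta$, and we give no bound on their size.
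\end{remark}

\section{Applications}

\subsection{On invariants of links and 3-manifolds}

A compact connected oriented 3-manifold with empty or toral boundary is a \emph{graph manifold} if it can be cut along tori, possibly compressible, into solid tori and copies of $\Sigma_3\times S^1$. This class is closed under connected sums. By geometrization, it consists of the manifolds none of whose prime summands has a hyperbolic piece.

\begin{theorem}\label{thm:links}
Let $L$ be a framed oriented link, possibly empty, in a closed connected oriented 3-manifold $M$. The invariants $Z(M,L;\bi)$ are determined by the modular data if and only if the exterior $X$ of $L$ is a graph manifold. If it is not, there are arbitrarily many UMTCs with isomorphic modular data on which $\sum_\bi|Z(M,L;\bi)|^2$ takes pairwise different values.
\end{theorem}

\begin{proof}
Suppose that $X$ is a graph manifold. By (T1)--(T3), $Z(X)$ is a power of $\xi$ times a contraction of copies of $e_0$, of the fusion product and of words in $S$ and $T$. The exponent and the pattern of contraction do not depend on $\C$. (This direction is familiar; see \cite{Ang26}.)

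Suppose that $X$ is not a graph manifold. If $L\neq\emptyset$, let $M'$ be the double of $X$ along its boundary. If $L=\emptyset$, let $M'=M\#(-M)$. The prime summands of $X$ with boundary are solid tori or have incompressible boundary, so a hyperbolic piece of $X$ persists in $M'$. When $\xi=1$, the invariant $Z(M')$ equals $\sum_\bi|Z(M,L;\bi)|^2$ in the first case and $D\,|Z(M)|^2$ in the second. Apply Proposition \ref{prop:closed} to $M'$.
\end{proof}

In particular, every hyperbolic knot or link in $S^3$ strongly distinguishes, in the sense of \cite{DT18}, some family of UMTCs with the same modular data. Taking for $M$ a mapping torus gives a statement on closed surfaces of genus at least two. The absolute value of the trace of a mapping class in the quantum representation is determined by the modular data if and only if the class has no pseudo-Anosov component.

\subsection{On the classification of UMTCs}

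We now ask how many traces must be added to the modular data in order to determine the category. Both of our answers use a standard consequence of invariant theory.

\begin{lemma}\label{lem:inv}
Let $H_1,\dots,H_s$ be finite-dimensional Hilbert spaces. Let $(x_\lambda)$, $(x'_\lambda)$ be families of tensors, with $x_\lambda$ and $x'_\lambda$ in the same tensor product of copies of the $H_j$ and their conjugates. Suppose that every complete contraction of a finite product of the $x_\lambda$ and $\overline{x_\lambda}$ equals the corresponding one for the $x'_\lambda$. Then some element of $K=\prod_jU(H_j)$ carries $x_\lambda$ to $x'_\lambda$ for all $\lambda$.
\end{lemma}

\begin{proof}
For a finite family, invariant polynomials in the entries and their conjugates separate the orbits of the compact group $K$, by the Stone-Weierstrass theorem and averaging. They are spanned by complete contractions, by the first fundamental theorem of invariant theory. The general case follows from the compactness of $K$.
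\end{proof}

The use of gauge-invariant polynomials in the $F$- and $R$-matrices goes back to \cite{HT15}. The killing ring, which also drives the proof in \cite{GR17}, turns them into link invariants.

\begin{proposition}\label{prop:complete}
Let $\phi$ be an isomorphism of modular data of UMTCs $\C$, $\C'$. If $\phi$ preserves the invariants of all coloured framed links in $S^3$, then it is induced by a unitary braided tensor equivalence. In particular, this holds if $\phi$ preserves all the traces $\tau_{k,\bi}(\beta)$.
\end{proposition}

\begin{proof}
The fusion rules agree, so we may identify each Hilbert space $H_{ij}^k=\Hom(a_k,a_i\times a_j)$ with its counterpart in $\C'$. The $F$- and $R$-matrices are tensors over these spaces. Up to a factor $d_l^{-1}$, each of their entries is the value of a closed ribbon graph whose vertices carry basis isometries $t^e$ or their adjoints. The same is true of the conjugate entries. A complete contraction is thus a multiple of the value of a ribbon graph in $S^3$ whose vertices come in pairs $t^e$, $(t^e)^*$, summed over a basis of some $H_{ij}^k$.

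Consider one pair. Bending the leg $k$ turns $t^e$ into $w^e\in\Hom(\id,a_i\times a_j\times\overline{a_k})$, with $(w^e)^*w^{e'}=d_k\delta_{e,e'}$. By an isotopy, which drags the edges along, bring the two vertices into the position $w^e\circ(w^e)^*$. The sum over $e$ is $d_k$ times the projection onto the $\id$-isotypic part of $a_i\times a_j\times\overline{a_k}$. By modularity, this projection is $D^{-2}\sum_ld_l$ times the three parallel strands encircled by a ring of colour $l$ \cite[Sec.~3.1]{BaKi01}. This removes the pair of vertices.

After all pairs are removed, the contraction is a linear combination of coloured link invariants. The links, colours and coefficients depend only on the pattern of contraction and on the dimensions. So all contractions agree for $\C$ and $\C'$. By Lemma \ref{lem:inv}, unitaries on the spaces $H_{ij}^k$ carry the $F$- and $R$-matrices of $\C$ to those of $\C'$. They define the tensor structure of the required equivalence \cite[Prop.~3.12]{DHW13}.

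Finally, every link is the closure of a braid $\beta$. Its invariant is $D^{-1}\sum_kd_k\tau_{k,\bi}(\beta)$, up to phases $\omega_i$ which correct the framing.
\end{proof}

The next result shows that no finite set of links can replace the set of all links. For $r=2$, the existence of inequivalent UMTCs with the same invariants of links with at most $r$ components is the theorem of \cite{LT26}. That proof varies a cocycle on $(\ZZ/p)^3$ by a class which vanishes on subgroups of rank two. We follow this idea, but take the group and the cocycle from a hyperbolic manifold.

\begin{theorem}\label{thm:incomplete}
For every $r$ there are a finite group $G$ of prime power order and $\alpha\in H^3(G,U(1))$ with the following properties. The categories $\C(G,1)$ and $\C(G,\alpha)$ are not braided equivalent. Yet a single isomorphism of their modular data preserves the invariants of all coloured framed links in $S^3$ with at most $r$ components, and the traces of all braids with fewer than $r$ cycles.
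\end{theorem}

\begin{proof}
We may assume $r\geq3$. We first find a prime $\ell$, a homomorphism $q:G\to G_1$ of finite $\ell$-groups and a class $\alpha_1\in H^3(G_1,U(1))$ such that
\begin{enumerate}
\item[(a)] $\alpha_1$ is trivial on every subgroup of $G_1$ generated by $r$ elements;
\item[(b)] the images under $q$ of two commuting elements generate a cyclic group;
\item[(c)] $\alpha:=q^*\alpha_1$ is non-trivial.
\end{enumerate}

Let $W$ be a closed oriented hyperbolic 3-manifold and $\Gamma=\pi_1W$. Step 4 above gives a prime $\ell$, a finite group $G_0$, a class $\alpha_0\in H^3(G_0,\mu_\ell)$ and $\rho:\Gamma\to G_0$ with $\langle\alpha_0,\rho_*[W]\rangle\neq1$. Choose a cofinal descending sequence of normal subgroups $\Gamma_\nu\subset\ker\rho$ of finite index in $\Gamma$. Let $P$ be a Sylow pro-$\ell$ subgroup of the profinite completion $\widehat\Gamma$. Its image $P_\nu$ in $\Gamma/\Gamma_\nu$ is a Sylow $\ell$-subgroup, and $P=\varprojlim P_\nu$.

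The pullback of $\alpha_0$ to $H^3(\Gamma/\Gamma_\nu,U(1))$ has order $\ell$, since it pairs non-trivially with $[W]$. Restriction to a Sylow $\ell$-subgroup is injective on $\ell$-torsion. Hence $\alpha_0$ is non-trivial in $H^3(P_\nu,U(1))$ for every $\nu$. On the other hand, Wilton and Zalesskii \cite[Thm.~F]{WZ17} proved that every finitely generated pro-$\ell$ subgroup of $\widehat\Gamma$ is a free pro-$\ell$ group.

Consider the set of $r$-tuples in $P_\nu$ generating a subgroup on which $\alpha_0$ is non-trivial, with coefficients in $\mu_\ell$. These finite sets form an inverse system. If none were empty, a point of the limit would generate a closed subgroup $H\subset P$ with $H^3(H,\mu_\ell)\neq0$, contrary to freeness. So (a) holds for some $G_1=P_{\nu_1}$, with $\alpha_1$ the pullback of $\alpha_0$.

Likewise, for $\nu\geq\nu_1$, the commuting pairs in $P_\nu$ with non-cyclic image in $G_1$ form an inverse system of finite sets. A point of the limit would generate a closed subgroup of $P$ which is abelian but not procyclic, again contrary to freeness. So (b) holds for some $G=P_\nu$, and (c) has been checked above.

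Call a compact connected oriented 3-manifold $X$ with toral boundary \emph{small} if $\dim H_1(X;\FF_\ell)\leq r$. By Burnside's basis theorem, the image of $\pi_1X$ in a finite $\ell$-group is then generated by $r$ elements. We claim that $\C(G,1)$ and $\C(G,\alpha)$ have the same invariant on every closed manifold $Y$ glued from small pieces $X_j$ along tori.

Take a map $Y\to BG$ and compose it with $BG\to BG_1$. By (b), the fundamental group of each gluing torus has cyclic image in $G_1$. A homomorphism from $\ZZ^2$ to a cyclic group kills a primitive vector, so the map extends over a solid torus bounded by the gluing torus. Cut $Y$ along each gluing torus and cap both sides with this solid torus, oppositely oriented. This writes the image of $[Y]$ in $H_3(G_1,\ZZ)$ as the sum of the classes of Dehn fillings of the $X_j$. Each of these classes comes from a subgroup generated by $r$ elements, so $\alpha_1$ is trivial on it by (a). The claim follows from (\ref{eq:DW}).

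For $Y=T^3$, the claim says that the spaces $V$, $V'$ of the two categories have the same dimension. Apply Lemma \ref{lem:inv} to the tensors $Z(X)$, where $X$ runs over all small manifolds with parametrized boundary. By (T1), and since $\xi=1$, their complete contractions are invariants of manifolds $Y$ as above. We obtain a unitary $\Phi:V\to V'$ which carries $Z(X)$ to $Z'(X)$ for every small $X$.

The manifolds $T^2\times[0,1]$ and $\Sigma_3\times S^1$ are small. So $\Phi$ intertwines $S$, $T$ and the fusion products, and it maps minimal idempotents to minimal idempotents. By the Verlinde formula these are the vectors $S_{0j}\,Se_j$. Hence $\Phi e_j$ is a positive multiple of a basis vector $e'_{\phi(j)}$, and the multiple is $1$ by unitarity. Thus $\phi$ is an isomorphism of modular data which preserves the entries of $Z(X)$ for all small $X$. Exteriors of links in $S^3$ with at most $r$ components are small. So are the mapping tori of braids with fewer than $r$ cycles.

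It remains to separate the two categories. By (c), $\alpha$ is non-trivial on some class in $H_3(G,\ZZ)$. Every such class has the form $\rho_*[M]$ for a closed connected oriented 3-manifold $M$. By (\ref{eq:DW}), the real part of $Z_{\C(G,\alpha)}(M)$ is strictly smaller than $Z_{\C(G,1)}(M)$. A braided equivalence of UMTCs preserves the positive dimensions, hence the twists and all 3-manifold invariants. So no such equivalence exists.
\end{proof}

Thus the modular data contain the traces of exactly those braids which have zero entropy. The traces of all braids contain the whole category, and to recover it in general one needs braids with arbitrarily many cycles.

\small
\begin{thebibliography}{BDG+18}

\bibitem[Ang26]{Ang26} N. Angelinos, A TQFT perspective on satellite constructions and toral decompositions, arXiv:2607.11108.

\bibitem[BaKi01]{BaKi01} B. Bakalov, A. Kirillov Jr., \emph{Lectures on tensor categories and modular functors}, AMS, 2001.

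\bibitem[Ban97]{Ban97} P. Bantay, The Frobenius-Schur indicator in conformal field theory, Phys. Lett. B 394 (1997).

\bibitem[BJT16]{BJT16} D. Barter, C. Jones, H. Tucker, Eigenvalues of rotations and braids in spherical fusion categories, arXiv:1611.00071.

\bibitem[BMS67]{BMS67} H. Bass, J. Milnor, J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$, Publ. Math. IH\'ES 33 (1967).

\bibitem[BDG+18]{BDG18} P. Bonderson, C. Delaney, C. Galindo, E. Rowell, A. Tran, Z. Wang, On invariants of modular categories beyond modular data, arXiv:1805.05736.

\bibitem[CGZ23]{CGZ23} F. Calegari, S. Garoufalidis, D. Zagier, Bloch groups, algebraic $K$-theory, units, and Nahm's conjecture, Ann. Sci. \'ENS 56 (2023).

\bibitem[DHW13]{DHW13} O. Davidovich, T. Hagge, Z. Wang, On arithmetic modular categories, arXiv:1305.2229.

\bibitem[DT18]{DT18} C. Delaney, A. Tran, A systematic search of knot and link invariants beyond modular data, arXiv:1806.02843.

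\bibitem[DW90]{DW90} R. Dijkgraaf, E. Witten, Topological gauge theories and group cohomology, Comm. Math. Phys. 129 (1990).

\bibitem[DLN15]{DLN15} C. Dong, X. Lin, S.-H. Ng, Congruence property in conformal field theory, Algebra Number Theory 9 (2015).

\bibitem[GR17]{GR17} L. Giorgetti, K.-H. Rehren, Bantay's trace in unitary modular tensor categories, Adv. Math. 319 (2017).

\bibitem[Gon99]{Gon99} A. Goncharov, Volumes of hyperbolic manifolds and mixed Tate motives, J. Amer. Math. Soc. 12 (1999).

\bibitem[HT15]{HT15} T. Hagge, M. Titsworth, Geometric invariants for fusion categories, preprint (2015).

\bibitem[KMS18]{KMS18} A. Kulkarni, M. Mignard, P. Schauenburg, A topological invariant for modular fusion categories, arXiv:1806.03158.

\bibitem[Lev89]{Lev89} M. Levine, The indecomposable $K_3$ of fields, Ann. Sci. \'ENS 22 (1989).

\bibitem[Liu21]{Liu21} Y. Liu, Finite quotients, arithmetic invariants, and hyperbolic volume, preprint (2021).

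\bibitem[LT26]{LT26} R. Luo, J. Tian, Inequivalent modular tensor categories with identical $S$, $T$ and $W$, arXiv:2609.33231.

\bibitem[MeSu90]{MeSu90} A. Merkurjev, A. Suslin, The group $K_3$ for a field, Izv. Akad. Nauk SSSR Ser. Mat. 54 (1990).

\bibitem[MS17]{MS17} M. Mignard, P. Schauenburg, Modular categories are not determined by their modular data, arXiv:1708.02796.

\bibitem[NRW24]{NRW24} S.-H. Ng, E. Rowell, X.-G. Wen, Recovering $R$-symbols from modular data, arXiv:2408.02748.

\bibitem[NgSc10]{NgSc10} S.-H. Ng, P. Schauenburg, Congruence subgroups and generalized Frobenius-Schur indicators, Comm. Math. Phys. 300 (2010).

\bibitem[RJ93]{RJ93} M. Rosso, V. Jones, On the invariants of torus knots derived from quantum groups, J. Knot Theory Ramifications 2 (1993).

\bibitem[She26]{She26} Y. Sheffer, Universal entanglement probes of topological order and locally-achiral manifolds, arXiv:2606.18361.

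\bibitem[Som81]{Som81} T. Soma, The Gromov invariant of links, Invent. Math. 64 (1981).

\bibitem[Sou79]{Sou79} C. Soul\'e, $K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale, Invent. Math. 55 (1979).

\bibitem[Sun21]{Sun21} H. Sun, Virtual domination of 3-manifolds II, arXiv:2110.10653.

\bibitem[Thu98]{Thu98} W. Thurston, Hyperbolic structures on 3-manifolds, II: Surface groups and 3-manifolds which fiber over the circle, arXiv:math/9801045.

\bibitem[Tur94]{Tur94} V. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.

\bibitem[TV17]{TV17} V. Turaev, A. Virelizier, \emph{Monoidal categories and topological field theory}, Birkh\"auser, 2017.

\bibitem[Wei13]{Wei13} C. Weibel, \emph{The $K$-book}, AMS, 2013.

\bibitem[WZ17]{WZ17} H. Wilton, P. Zalesskii, Distinguishing geometries using finite quotients, Geom. Topol. 21 (2017), arXiv:1411.5212.

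\bibitem[Yan25]{Yan25} K. Yanagida, Parabolic Dijkgraaf-Witten invariants of links in the 3-sphere, arXiv:2502.11776.

\end{thebibliography}

\end{document}
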